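\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Conj}{Conjecture}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\it Proof}. }
\title{The hexagonal versus every other plane lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Schmutz Schaller's conjecture on maximal lengths is proved in dimension two: for every $k$, the $k$-th length of the hexagonal lattice exceeds that of any other plane lattice of the same covolume. The proof combines a second moment estimate, uniform in the lattice, with an identity of Chebyshev type. It uses results of Moree and te Riele and Platt's verification of zeros of Dirichlet $L$-functions.
\end{abstract}

\section{Introduction}
Let $\ell_1(L)<\ell_2(L)<\cdots$ be the lengths of the non-zero vectors of a lattice $L$, each length being listed once. Schmutz Schaller \cite[p.~201]{SS} conjectured that in dimensions 2 to 8 the best lattice packings have `maximal lengths'. In the plane this reads as follows.

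\begin{Conj}
Let $H$ be the hexagonal lattice of covolume $1$. If a plane lattice $L$ of covolume $1$ is not isometric to $H$, then $\ell_k(L)<\ell_k(H)$ for every $k\ge1$.
\end{Conj}

The case $k=1$ is classical. K\"uhnlein \cite{Ku} settled the non-arithmetic lattices. Moree and te Riele \cite{MR} settled the square lattice, in the sharper form $B_1(x)\ge B_3(x)$, where $B_j(x)$ counts the positive integers $n\le x$ of the form $s^2+jt^2$. Moree and Osburn \cite{MO} showed that $H$ has asymptotically the fewest distances, which gives the inequality for each fixed $L$ once $k$ is large enough. In dimension three the conjecture is false (Willging \cite{Wi}). We prove it for all plane lattices and all $k$.

\begin{Thm}\label{main}
Conjecture {\rm 1} is true.
\end{Thm}

Throughout, $\xi=2x/\sqrt3$, and $N_L(x)$ is the number of $k$ with $\ell_k(L)^2<\xi$. Since $B_3(x)$ counts the $k$ with $\ell_k(H)^2\le\xi$, we have to show that
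\begin{equation}\label{goal}
N_L(x)\ge B_3(x)\qquad\text{for every }x .
\end{equation}

In an initial range we bound $N_L$ below by Cauchy's inequality. Second moments were used in this way by Blomer and Granville \cite{BG}. Here good explicit constants are needed for all discriminants at once, and they come from a packing argument. We then extend the range to infinity with the identity for $\sum\log n$ on which \cite{MR} rests. That identity needs a multiplicative set, but it survives as an inequality for the minimum of $N_L$ over the classes of one discriminant.

Apart from results quoted from \cite{MR,Pl,PT}, no machine computation is used. The finite checks consist of listing small values of quadratic forms and evaluating elementary functions. They were made by hand, and the data for the small discriminants are in Section 8.

\section{Preliminaries}
Lattices have covolume 1 unless stated otherwise. In a reduced basis
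$$|v|^2=\big((s+\alpha t)^2+y^2t^2\big)/y,\qquad 0\le\alpha\le\tfrac12,\quad \alpha^2+y^2\ge1 .$$
So $y=y(L)\ge\sqrt3/2$, with equality only for $H$. The vectors with a given $t$ form {\it row} $t$. Row 0 shows that
\begin{equation}\label{row0}
N_L(x)\ge\sqrt{y\xi}-1 .
\end{equation}

We call $L$ {\it arithmetic of discriminant} $-D$ if $f(v)=\Delta|v|^2$, with $\Delta=\sqrt D/2$, is a primitive integral form. It is {\it principal} if $f$ represents 1. For arithmetic $L$ we have $y\le\Delta$, and $N_L(x)$ counts the positive values of $f$ below $X=x\sqrt{D/3}$. Write $D=c^2D_0$, where $-D_0$ is the discriminant of $K=\mathbb Q(\sqrt{-D})$. After scaling, $L$ is an invertible ideal of the order of conductor $c$, and $f(v)$ is the norm of $v\mathfrak a^{-1}$, where $\mathfrak a=\mathcal O_KL$; see \cite{Cox}.

Put $\mathcal K(L)=-\log(y|\eta(\alpha+iy)|^4)$, with $\eta$ Dedekind's function. Then $|\mathcal K-\frac\pi3y+\log y|\le0.0175$. Kronecker's limit formula \cite{Si} states that
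$$\sum_{v\ne0}|v|^{-2s}=\frac\pi{s-1}+\pi\big(2\gamma-2\log2+\mathcal K(L)\big)+O(s-1).$$
Define $\gamma_K$ by $\zeta_K'/\zeta_K(s)=-1/(s-1)+\gamma_K+O(s-1)$, and let $\overline{\mathcal K}$ be the mean of $\mathcal K$ over the ideal classes of $K$. Then
\begin{equation}\label{gam}
\gamma_K=\overline{\mathcal K}+2\gamma-\log(2\sqrt{D_0})\le\tfrac\pi6\sqrt{D_0}-\log D_0+1.18 .
\end{equation}
For the non-trivial zeros $\rho$ of $\zeta_K$ one has (cf.\ \cite{Ih})
\begin{equation}\label{Z}
Z:=\sum_\rho\frac1{\rho(1-\rho)}=2\gamma_K+\log D_0+2-2\gamma-2\log2\pi .
\end{equation}

Let $d=D$ for odd $D$ and $d=D/4$ for even $D$. For $p\mid D$ let $j_p$ be the exponent of $p$ in $d$. Put $E_p=j_p$ for odd $p$, and $E_2=\max(1,2j_2-1)$. The difficulty of a discriminant is measured by
$$\kappa=\kappa(D)=\frac1{\sqrt D}\prod_{p\mid D}\Big(1+E_p\frac{p-1}{p+1}\Big).$$

\begin{Lem}\label{kappa}
We have $\kappa(D)\le1.66D^{-1/4}$ and $\kappa(D)\le\kappa(D_0)\le1.38D_0^{-1/4}$. Moreover:
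\begin{itemize}
\item $\kappa>0.361$ exactly for $D=3,4,12,16,27,28$ and the $24$ values in Table {\rm 1};
\item $0.335<\kappa\le0.361$ exactly for $D=31,40,52,91,128,135,160,192$ {\rm (list I)};
\item $0.3<\kappa\le0.335$ exactly for $D=56$, $68$, $72$, $87$, $95$, $100$, $108$, $112$, $119$, $120$, $132$, $140$, $144$, $147$, $175$, $180$, $195$, $224$, $231$, $240$, $288$, $315$, $320$, $384$, $480$ {\rm (list II)}.
\end{itemize}
\end{Lem}
\pf The function $\kappa$ is a product of local factors, none of which increases when $D$ is multiplied by a square. The local factors of $\kappa D^{1/4}$ at $2,3,5,7,11$ are at most $1.1893$, $1.1548$, $1.1146$, $1.076$, $1.0067$, and the others are at most 1. For $D=D_0$ the first two bounds can be replaced by 1 and $1.14$. Hence $\kappa>0.3$ forces $D<938$, and the lists follow by evaluation. \qed

\section{On the size of $B_3(x)$}
For $x\ge52$ put
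$$F(x)=\min\Big\{0.28x+\sqrt x-1.6,\ \frac{0.684x}{\sqrt{\log x-2.3}}\Big\}.$$
The two expressions cross near $x=1560$. The function $F$ is concave and $F(x)/x$ is decreasing.

\begin{Lem}\label{B3}
We have $B_3(x)\le F(x)+1$ for $x\ge52$, and $B_3(x)\le F(x)$ for $x\ge1300$.
\end{Lem}
\pf Let $b_3$ be the characteristic function counted by $B_3$. Define $\Lambda_3$ by $b_3\log=b_3*\Lambda_3$, and put
$$\psi(t)=\sum_{n\le t}\Lambda_3(n),\qquad H_3(t)=\sum_{n\le t}\frac{\Lambda_3(n)}n-\frac{\log t}2 .$$
From \cite[Theorem 4, Section 9, Lemma 8]{MR} we take three facts: $H_3(t)<0.276$ for $t\ge1$; $H_3(t)<0.1555$ for $t\le1.083\cdot10^{10}$; and $\psi(t)\le0.5176t+23.2$ for all $t$. Evaluating $\psi$ below 373 refines the last of these to
$$\psi(t)\le0.5176t+\sum_{t_j\le t}e_j,$$
where $(t_j)=(4,7,13,19,31,73,373)$ and $(e_j)=(0.42,0.46,0.49,1.4,2.53,3.3,14.6)$.

Write $u=\log x$, $\mu_3(x)=\sum_{n\le x}b_3(n)/n$ and $I(u)=\int_0^u\mu_3(e^s)\,ds$. Then
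$$u\mu_3(x)-I(u)=\sum_{n\le x}\frac{b_3(n)\log n}n=\frac{I(u)}2+\sum_{n\le x}\frac{b_3(n)}nH_3\Big(\frac xn\Big).$$
As long as $H_3\le C$, this gives $(u-C)\mu_3\le\frac32I$, so that $I(u)(u-C)^{-3/2}$ decreases. Since $I(\log128)<8.8927$, we obtain $\mu_3(x)\le1.3106\sqrt{u-0.1555}$ for $\log128\le u\le23.1$, and $\mu_3(x)\le1.321\sqrt{u-0.276}$ for larger $u$.

From $\sum_{n\le x}b_3(n)\log n=\sum_nb_3(n)\psi(x/n)$ and $\psi(t)=0$ for $t<3$ we get
\begin{equation}\label{b3rec}
uB_3(x)\le\int_1^x\frac{B_3(t)}t\,dt+xA_3(u)+\sum_je_jB_3(x/t_j)\qquad(x\ge384).
\end{equation}
Here $A_3(u)=0.6784\sqrt{u-1.254}$ for $u\le24.19$, and $A_3(u)=0.6838\sqrt{u-1.374}$ for larger $u$.

A direct count shows that for $t\le1300$ we have $B_3(t)\le0.28t+\sqrt t$ and $B_3(t)\le t^{0.87}$, and also $B_3(t)\le F(t)+1$ if $t\ge52$. For $x\ge1300$ we use induction. If $u\le11.5$, inserting $B_3(t)\le0.28t+\sqrt t$ in (\ref{b3rec}) gives
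$$B_3(x)/x\le\big(A_3(u)+0.406+4.44e^{-u/2}\big)/u<F(x)/x .$$
If $u>11.5$, then $F(x)>x^{0.87}$, and so $B_3(t)\le F(x)(t/x)^{0.87}$ for $t<x$. Now (\ref{b3rec}) gives $uB_3(x)\le xA_3(u)+1.812F(x)<uF(x)$. \qed

\section{The toolbox}
We begin with the first sixteen lengths. Put
$$(X_1,\dots,X_{16})=(1,\,1.8,\,3,\,5,\,7,\,9,\,10,\,13,\,16,\,17,\,21,\,25,\,26,\,31,\,36,\,37).$$
Then $B_3(x)<k$ for $x<X_k$, and $2.853<\sum1/X_k<2.855$.

\begin{Lem}\label{small}
Unless $L$ is principal with $D<31$, we have $N_L(X_k)\ge k$ for $k\le16$. In particular {\rm(\ref{goal})} holds for $x<39$.
\end{Lem}
\pf Put $w=2y/\sqrt3>1$ and $X=X_k$. We need $k$ positive values of $(s+\alpha t)^2+\frac34w^2t^2$ below $wX$. Row 0 supplies them if $wX>k^2$, so assume $w\le k^2/X$. This settles $k=1$. For $k=2$ take the values 1 and $\alpha^2+y^2$, or 1 and $(1-\alpha)^2+y^2$ if $\alpha^2+y^2=1$. Now let $k\ge3$, and put $R_t^2=wX-\frac34w^2t^2$, which is concave in $w$.

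Suppose $0<\alpha<\frac12$. Row 1 gives at least $\lfloor2R_1\rfloor$ distinct values. If $w\ge2$, then $2R_1\ge k$, since this holds at $w=2$ and at $w=k^2/X$. Let $w<2$. A value common to rows 0 and 1 satisfies $s_0^2-r^2=y^2<3$, with $r=|s+\alpha|$. It is determined by $s_0-r$, which must be $\alpha$ or $1-\alpha$. Hence we have at least $\lfloor2\sqrt{X-3/4}\rfloor+(\lfloor\sqrt X\rfloor-2)_+=k$ values.

Suppose $\alpha\in\{0,\frac12\}$. Rows $0,1,2$ give at least $\lceil R_0\rceil-1$, $\lceil R_1-\frac12\rceil$, $\lceil R_2\rceil$ values respectively. Rows 0 and 1 meet only if $L$ is principal with $D=3w^2$. In that case $31\le D\le143$ and $w>3.2$. Common values come from writing $D$ as a difference of two squares, so there are at most 3 of them, or 4 if $D=135$ (which forces $k=16$). The two counts add up to at least $k+3$, and to at least $k+4$ if $k\ge8$, which suffices.

If rows 0 and 1 do not meet, they give $k$ values when $w\ge2$ or $k\le5$. There remains $w<2$, $k\ge6$. Here $R_t^2>X-\frac34t^2$ for $t\le2$, and the three counts add up to at least $k+2$. Put $n=3w^2<12$. Values common to rows 0 and 2 come from writing $n$ as a difference of two squares, and those common to rows 1 and 2 from writing $3n$ so. There are at most two of each kind. Both kinds occur only if $L$ is principal with $D=n$, which is excluded. \qed

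Let $U_\theta=U_\theta(\xi)=\sum(1-|v|^2/\xi)^\theta$, summed over the pairs $\pm v$ in $L$ with $0<|v|^2<\xi$.

\begin{Lem}\label{sums}
{\rm a)} The number of points with $|v|^2<\xi$ in any translate of $L$ differs from $\pi\xi$ by at most $2\sqrt{\xi/y}+1+1.73y^{3/4}\xi^{1/4}$.\\
{\rm b)} If $\xi\ge\max(45,y)$, then
$$U_{1/2}\ge\tfrac\pi3\xi-0.68-\tfrac\pi{12}y-0.753\,\xi^{1/4}y^{-3/4},\qquad U_1\le\tfrac\pi4(\xi+y/5).$$
\end{Lem}
\pf Poisson summation and the bound $\sqrt z\,|J_1(z)|<0.826$ for the Bessel function give
\begin{equation}\label{pois}
\Big|\sum_{n\in\mathbb Z}\big(R^2-(n+\theta)^2\big)_+^{1/2}-\frac\pi2R^2\Big|\le0.861\sqrt R .
\end{equation}
We also have
\begin{equation}\label{parab}
\sum_{n\in\mathbb Z}(R^2-n^2)_+\ge\tfrac43R^3-\tfrac13R,
\end{equation}
because on $[m,m+1]$ the difference equals $\frac13(R-m)(m+1-R)(4R+2m+1)$.

Take $R=\sqrt{\xi/y}$. For a), count each of the at most $2R+1$ rows with an error at most 1, and add the row lengths by (\ref{pois}). For $U_{1/2}$, apply (\ref{pois}) within each row, add the main terms by (\ref{parab}), and add the errors by $\sum(R^2-n^2)_+^{1/4}\le1.749R^{3/2}+R^{1/2}$.

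For $U_1$, tile the plane with rectangles of sides $y^{\pm1/2}$ centred at the lattice points. Averaging over a rectangle raises $|v|^2/\xi$ by $\epsilon=(y+1/y)/(12\xi)$. By convexity, $2U_1+1\le\int(1+\epsilon-|v|^2/\xi)_+dv=\frac\pi2\xi(1+\epsilon)^2$. \qed

\begin{Lem}\label{quad}
Let $Q=\sum(1-S^2/A^2-T^2/B^2)_+$, summed over $S,T\ge1$ with $S\equiv T\pmod2$. Put $n=AB$. Then $Q\le(\frac\pi{16}n-0.137\sqrt n)_+$.
\end{Lem}
\pf Assume $A\le B$. If $n\le7$, only $(1,1)$ and $(1,3)$ can contribute. So $Q\le(1-2/n)_++(1-6/n)_+$, and the claim follows. Now let $n>7$.

If $A\le2$, then only $S=1$ occurs. Averaging over the intervals $[T-1,T+1]$ gives $Q\le\frac B3(1-A^{-2}+\frac13B^{-2})_+^{3/2}\le0.115n$, which suffices.

If $A>2$, average over the squares $|s-S|+|t-T|\le1$ for all integers $S\equiv T$, and use (\ref{parab}) on the axes. With $\epsilon=(A^{-2}+B^{-2})/6<0.066$ we obtain
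$$4Q+\tfrac23(A+B)(1-1/n)-1\le\tfrac\pi4n(1+\epsilon)^2 .$$
Thus, with $\sigma=A+B$,
$$Q-\tfrac\pi{16}n\le0.0677(\sigma^2/n-2)-\tfrac\sigma6(1-1/n)+\tfrac14 .$$
The right side decreases on $2\sqrt n\le\sigma\le2+n/2$, and at $\sigma=2\sqrt n$ it is below $-0.137\sqrt n$. \qed

A {\it direction} of $L$ is a line $e$ spanned by a lattice vector. Let $t_L(e)$ be the least squared length of a non-zero lattice vector on $e$. Put
$$\chi(\sigma)=\frac4\pi\int_\sigma^\infty(1-s^2)_+^{1/2}ds,\qquad \mathcal F(L,T)=\sum_e\frac{\chi\big(\sqrt{t_L(e)/T}\,\big)}{t_L(e)},$$
and note that $\chi(\sigma)\ge(1-4\sigma/\pi)_+$. The next lemma is a form of the disjointness of Ford circles \cite{Fo}.

\begin{Lem}\label{ford}
For $T\ge10$ we have $\mathcal F(L,T)\le\log T+y-\log y-C$, where $C=1.247$ if $y\le T$ and $C=1$ otherwise.
\end{Lem}
\pf Write $t_e=t_L(e)$. A substitution shows that
$$\mathcal F=\frac2\pi\int_0^T\sum_e(\tau/t_e-1)_+^{1/2}\,\frac{d\tau}{\tau^2}.$$
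Let $Y=\max(1,y)$ and $\tau>Y$. Consider the arc of angles $\theta$ modulo $\pi$, measured from $e$, on which $t_e(\tau\sin^2\theta+\tau^{-1}\cos^2\theta)<1$. These arcs are disjoint, since a lattice of covolume 1 has no two independent vectors shorter than 1. The sine of half the length of such an arc is $\sqrt{(\tau/t_e-1)/(\tau^2-1)}$. So the sum over $e$ is at most $\frac\pi2\sqrt{\tau^2-1}$.

For $\tau<Y$ only row 0 can contribute. By concavity in $\sigma^2$ we have $(1-\chi(\sigma))/\sigma\ge\frac4\pi-(\frac4\pi-1)\sigma^2$ for $\sigma\le1$. If $y\le T$, it follows that
$$\mathcal F\le Y\chi(1/Y)+\log(T/Y)-\tfrac14(Y^{-2}-T^{-2})\le\log(T/Y)+Y-1.247,$$
and $Y-\log Y\le y-\log y$. If $y>T$, then $\mathcal F=y\chi(1/\sqrt{yT})\le y-1.27\sqrt{y/T}\le y-1-\log(y/T)$. \qed

\section{On vectors of equal length}
Suppose that $e$ and $e^\perp$ are both directions of $L$, with primitive vectors $\mathbf a,\mathbf a'$. Let $m=|\mathbf a||\mathbf a'|$ be the index of the lattice they span. Put $\iota(e)=m$ if $m$ is odd and $\iota(e)=m/2$ if $m$ is even. Then $\iota(e)=[L:L\cap\sigma_eL]$, where $\sigma_e$ is the reflection in $e$. Each such pair $\{e,e^\perp\}$ imposes a rational linear condition on the Gram matrix. So a non-arithmetic lattice has at most one pair. In an arithmetic lattice every direction belongs to one.

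Let $L$ be arithmetic. For $p\mid D$ let $\mathcal T_p$ be the path with vertices $0,1,\dots,j_p$. If $p=2$, attach a leaf $i'$ to each vertex $i$ with $0<i<j_2$, and to the vertex 0 if $j_2=0$. The tree $\mathcal T_p$ has $E_p$ edges. For $v=(v_p)$ and $v'=(v'_p)$ in $\prod\mathcal T_p$ put $\langle v,v'\rangle=\prod p^{{\rm dist}(v_p,v_p')}$. Put
$$w_v(s)=\prod_{p\mid D}\Big(1-\frac{\deg v_p}{p^s+1}\Big),\qquad w_v=w_v(1)\ge0 .$$
These are the usual weights of a tree in the theory of magnitude, cf.\ \cite{Le}. Writing $\deg v_p$ as a sum over edges, one finds
\begin{equation}\label{tree}
\sum_vw_v(s)\langle v,v'\rangle^{-s}=1,\qquad\sum_vw_v=\kappa\sqrt D .
\end{equation}

\begin{Lem}\label{local}
There are lattices $L_v$ with the same directions as $L$, and vertices $\pi(e)$ of positive weight, such that $t_{L_v}(e)=\iota(e)\langle v,\pi(e)\rangle/\Delta$.
\end{Lem}
\pf The bilinear form $(\ ,\ )$ with $(v,v)=\sqrt d\,|v|^2$ is integral and primitive of determinant $d$. If $g$ generates the ideal $(\mathbf a,L)$, then $(\mathbf a,\mathbf a)=gm$. For odd $D$ the number $m$ is even and $t_L(e)=g\iota(e)/\Delta$. For even $D$ we have $t_L(e)=gm/\Delta$.

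Let $p\mid D$ and $j=j_p$. Over $\mathbb Z_p$ the form is a unit times $s^2+d't^2$, with $d'$ of valuation $j$. The $p$-part of $g$ is $p^{i(e)}$, where $i(e)=\min(j,{\rm ord}_ps)$ for $\mathbf a=(s,t)$. To the vertex $i$ attach the sublattice $p^i\mid s$. After rescaling, it multiplies $t_L(e)$ by $p^{|i-i(e)|-i(e)}$.

Let $p=2$. Then $m$ is even exactly if $0<i(e)<j$, or if $j=0$ and $s\equiv t\pmod2$. To the leaf $i'$ attach the sublattice $2^i\mid s$, $s/2^i\equiv t\pmod2$. Relative to the vertex $i$, it halves $t(e)$ if $i=i(e)$ and $m$ is even, and doubles it otherwise.

Let $L_v$ be the rescaled sublattice given by these local conditions. Take $\pi(e)_p=i(e)$, except that $\pi(e)_2=i(e)'$ if $m$ is even. \qed

Let $L^0$ be the principal lattice of discriminant $-D$.

\begin{Lem}\label{positive}
We have $\sum_vw_v\mathcal K(L_v)\le\sum_vw_v\mathcal K(L^0_v)$.
\end{Lem}
\pf Let $s>1$. On the orthogonal group of $L\otimes\mathbb Q$ the function $\phi(g)=[L:L\cap gL]^{-s}$ is positive definite. Indeed, $[gL:gL\cap hL]=\prod_pp^{n_p/2}$, where $n_p$ is the distance between $gL$ and $hL$ in the tree of $p$-adic lattice classes. For $t>0$ the kernel $e^{-t\,{\rm dist}}$ on a tree is positive definite (cf.\ \cite{Ha}).

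The rotations form a countable abelian group $\mathcal R$. Let $\sigma$ be a reflection and $\mathcal A\subset\mathcal R$ a finite set. Cauchy's inequality for $\phi$ gives
$$\sum_{g,h\in\mathcal A}\phi(g^{-1}h\sigma)\le\sum_{g,h\in\mathcal A}\phi(g^{-1}h).$$
Divide by $|\mathcal A|$ and let $\mathcal A$ run through a F{\o}lner sequence. This yields $\sum_e\iota(e)^{-s}\le\sum_{g\in\mathcal R}\phi(g)$. The right side depends only on $D$, since $L$ is locally principal. For $L^0$ we have equality, as $L^0$ is fixed by a reflection.

By (\ref{tree}) and Lemma \ref{local}, $\sum_e(\Delta/\iota(e))^s=\sum_vw_v(s)\sum_et_{L_v}(e)^{-s}$. Subtract this expression for $L$ from the one for $L^0$, let $s\to1$, and apply Kronecker's formula. \qed

We need some constants that depend only on $D$. If $v_p$ is $i_p$ or $i_p'$, put $\log\lambda_v=|\sum_p(i_p-j_p/2)\log p|$. Put $Y_v=\lambda_v/2$ if $D$ is odd or $v_2$ is one of the attached leaves, and $Y_v=\lambda_v$ otherwise. Let $\bar\ell$ be the mean of $\log Y_v$ with the weights $w_v$. Let $\beta$ be the maximum of $\sum_vw_v\langle v,v'\rangle^{-1/2}$ over the $v'$ of positive weight. Finally put
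$$\vartheta=\frac{\beta^2}{\sqrt D},\qquad A_0=\frac1{\sqrt D}\sum_vw_vY_v,\qquad z(D)=1+A_0+\kappa\Big(1.374+\log\vartheta-\frac3\pi\bar\ell\Big).$$

\begin{Prop}\label{second}
For $x\ge39$ we have
\begin{equation}\label{sm}
N_L(x)\ge\frac{4\pi}9\cdot\frac{\xi-1.3-0.6y-1.44\,\xi^{1/4}y^{-3/4}}{z+\kappa\log\xi}.
\end{equation}
Here one may take $z=2$ if $\kappa\le0.361$, and $z=z(D)$ if $D$ is in Table {\rm1}. For non-arithmetic $L$ one may take $z=2$ and $\kappa=0$.
\end{Prop}
\pf By (\ref{row0}) we may assume $y\le\xi$. Let $r(n)$ be the number of pairs $\pm v$ with $|v|^2=n$. Cauchy's inequality gives
$$U_{1/2}^2\le N_L(x)\sum_nr(n)^2(1-n/\xi)_+ .$$
If $|v|=|v'|$ and $v'\ne\pm v$, then $v+v'$ and $v-v'$ are orthogonal. So, up to sign, $v$ and $v'$ are $(S\mathbf a\pm T\mathbf a')/2$ with $S,T\ge1$. Here $S\equiv T\pmod2$ if $m$ is even, and $S,T$ are even if $m$ is odd. Hence the sum over $n$ equals $U_1+\sum_eQ_e$, where $Q_e=\sum_{S,T}(1-|v|^2/\xi)_+$.

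For even $m$, Lemma \ref{quad} applies to $Q_e$ with $AB=2\xi/\iota(e)$. For odd $m$ it applies with the same $AB$, after we replace $(S,T)$ by whichever of $(S/2,T)$ and $(S/2,T-1)$ has entries of equal parity. This replacement can only increase the terms. Thus
$$\mathcal S:=\frac4{\pi\xi}\sum_eQ_e\le\frac12\sum_e\frac1{\iota(e)}\Big(1-0.4933\sqrt{\iota(e)/\xi}\Big)_+ .$$
By Lemma \ref{sums}b it suffices to show that $1+\mathcal S\le z+\kappa\log\xi$. For non-arithmetic $L$ this is now clear.

Let $L$ be arithmetic, $\theta\ge\max(\vartheta,0.1)$ and $T=13.33\,\theta\xi$. Write $t=\iota(e)/\Delta$. By Lemma \ref{local} and (\ref{tree}),
$$\sum_vw_v\frac{\chi\big(\sqrt{t_{L_v}(e)/T}\,\big)}{t_{L_v}(e)}\ge\frac1t\Big(1-\frac{4\beta}\pi\sqrt{\frac tT}\Big)_+\ge\frac\Delta{\iota(e)}\Big(1-0.4933\sqrt{\iota(e)/\xi}\Big)_+ .$$
Therefore $\mathcal S\le D^{-1/2}\sum_vw_v\mathcal F(L_v,T)$. We apply Lemma \ref{ford}, noting that $y(L_v)\le\Delta$, and then Lemma \ref{positive}, noting that $y-\log y\le\frac3\pi\mathcal K+0.0232$ for every lattice.

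Let $e_0,e_0^\perp$ be the real and imaginary axes of $L^0$, for which $\iota=1$. The lattice $L_v^0$ is symmetric in them, and is similar to $\mathbb Z+i\lambda_v\mathbb Z$ or $\mathbb Z+\frac12(1+i\lambda_v)\mathbb Z$ according as $Y_v=\lambda_v$ or $\lambda_v/2$. The product for $\eta$ gives $\frac3\pi\mathcal K(L_v^0)\le Y_v-\frac3\pi\log Y_v+0.0072$. Also $Y_v$ is the larger of $1/t_{L_v^0}(e_0)$ and $1/t_{L_v^0}(e_0^\perp)$, so that $A_0\le1$ by (\ref{tree}). Altogether, if $\Delta\le T$,
\begin{equation}\label{S}
\mathcal S\le A_0+\kappa\big(\log\xi+1.374+\log\theta-\tfrac3\pi\bar\ell\,\big).
\end{equation}
If $\Delta>T$, the same holds with $1.621$ in place of $1.374$. Taking $\theta=\vartheta$ proves the claim for Table 1.

Now let $\kappa\le0.361$. We show that $\bar\ell>0.2798$. The terms $(i_p-j_p/2)\log p$ are independent and symmetric under the weights. So the mean of $\log\lambda_v$ is at least the mean absolute value of any one of them. If $d\nmid720$, one of these is at least $\frac12\log7$, and $\frac12\log7-\log2>0.2798$. If $d\mid720$, then $D$ is even and $d$ is divisible by 5, 9 or 16. The mean of $\log\lambda_v$ then exceeds $0.8$, and the attached leaves carry at most $3/5$ of the weight, so again $\bar\ell>0.2798$.

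By Cauchy's inequality and (\ref{tree}) we have $\vartheta\le\kappa$. For the twelve $D$ with $0.33<\kappa\le0.361$, evaluation gives $\vartheta<0.3$. Take $\theta=0.33$ if $D\le10^4$, so that $\Delta\le T$, and take $\theta=0.17$ otherwise. In both cases (\ref{S}) or its variant gives $\mathcal S\le1+\kappa\log\xi$. \qed

\section{From a finite range to all $x$}
In this section $D_0\le4\cdot10^5$. The zeros of $\zeta_K$ in the critical strip with $|\Im\rho|\le10^8/D_0$ lie on the critical line, by Platt \cite{Pl} for the $L$-factor and by \cite{PT} for $\zeta$. Write $-\zeta_K'/\zeta_K(s)=\sum\Lambda_K(n)n^{-s}$, and put
$$c_0=\frac{\zeta_K'}{\zeta_K}(0)=2+\gamma_K-Z,\qquad\tau=4\cdot10^{-7}D_0,\qquad\delta(t)=\frac{Z+0.07}{\sqrt t}+\tau .$$
The explicit formula used below is of the kind found in \cite{Ih,LLS}.

\begin{Lem}\label{expl}
For $t\ge1$ we have
$$\Phi(t):=\sum_{n\le t}\frac{\Lambda_K(n)}n\Big(1-\frac nt\Big)=\log t-(1+\gamma_K)\Big(1-\frac1t\Big)+E(t),$$
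where $-2Zt^{-1/2}-\tau\le E(t)\le\max(Z,1)t^{-1/2}+\tau$. If $t\ge430\max(c_0^2,1)$ and $\delta(t)\le1/4$, then $\sum_{n<t}\Lambda_K(n)\ge t(1-2\sqrt{\delta(t)})$.
\end{Lem}
\pf Contour integration gives
$$E(t)=\sum_\rho\frac{t^{\rho-1}}{\rho(1-\rho)}+\frac{1-Z}t-\sum_{k\ge1}\frac{t^{-k-1}}{k(k+1)} .$$
Let $h=10^8/D_0$. The zeros with $|\Im\rho|\le h$ contribute at most $Zt^{-1/2}$ in absolute value. The Hadamard product shows that $\sum_\rho\Re\frac1{h-\rho}\le\log(h\sqrt{D_0})\le\log10^8$. A zero with $|\Im\rho|>h$ adds at least $(h-1)/(2|\Im\rho|^2)$ to this sum. So these zeros contribute at most $\tau$ to $E(t)$, and the bounds for $E$ follow.

Under the further hypotheses, $|\Phi(s)-\log s+1+\gamma_K|\le\delta(s)$ for $s\ge t/2$. Now use
$$\sum_{n<t}\Lambda_K(n)\ge\frac t\epsilon\Big(\Phi(t)-\Phi\Big(\frac t{1+\epsilon}\Big)\Big)$$
with $\epsilon=2\sqrt{\delta(t)}$. \qed

Let $\chi_K$ be the character of $K$. Put $\Lambda_D(p^j)=\log p$ if $p\nmid c$ and $p$ is not inert. For the other primes put $\Lambda_D(p^j)=2\log p$ for even $j$. Let $\Lambda_D$ vanish elsewhere. Then $\Lambda_D(n)\ge\frac12\Lambda_K(n)$, except at odd powers of the primes dividing $c$. Put
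$$b_+=\sum_{p\mid c}\frac{1+\chi_K(p)}2\cdot\frac{p^{0.8}\log p}{p^{1.6}-1}\le0.86\log c,\qquad b_-=\sum_{n\le100}\frac{(\Lambda_D(n)-\frac12\Lambda_K(n))_+}n,$$
$$b=\tfrac12\log(D/3)-0.997+\tfrac12\max(\gamma_K,0)+b_+-b_- .$$

We consider functions $G(t)=\#\{k\le n:x_k<t\}+G_2(t)$. Here $G_2\ge0$ is continuous and vanishes near 0, and $G_2'$ has total variation at most 2. Fix $x_0=e^{u_0}$ with $u_0\ge12$, such that the points $t=x_0/x_k$ satisfy the last two hypotheses of Lemma \ref{expl}. Put
$$\Sigma=\sum_{k\le n}\frac1{x_k},\qquad\mu=\Sigma+\int_0^{x_0}\frac{G_2(t)}{t^2}\,dt-\frac n{x_0}-1.368\sqrt{u_0-2.3},$$
$$J=\sup_{x\ge x_0}\int_0^x\sqrt{t/x}\,\big(|dG_2'|+(dG_2')_+\big),\qquad\mathcal E=2\sum_{k\le n}\frac{\sqrt{\delta(x_0/x_k)}}{x_k}+J\max(Z,1)+2\tau .$$

\begin{Prop}\label{prop}
Suppose that $G=F$ on $[x_0,\infty)$, and that $N_L\ge G$ on $(0,x_0]$ for every $L$ of discriminant $-D$. Suppose that $G(t)/t$ decreases for $t\ge\sqrt{x_0}$, and that $G(t)\le F(x)(t/x)^{0.8}$ whenever $t\le x$ and $x\ge x_0$. If
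\begin{equation}\label{crit}
\mu>\frac{1.368}{\sqrt{u_0-2.3}}\,(b+2.3)+\mathcal E,
\end{equation}
then $N_L(x)\ge F(x)$ for all these $L$ and all $x\ge x_0$.
\end{Prop}
\pf Suppose not, and let $x\ge x_0$ be the infimum of the points at which this fails for some $L$.

If $\Lambda_D(q)\ne0$, then $L$ has a sublattice of index $q$ and discriminant $-D$ on which $q\mid f$. It is $\mathfrak p^jL$ or $p^{j/2}L$, where $q=p^j$ and $\mathfrak p\mid p$. So at least $G(x/q)$ of the values of $f$ below $X$ are divisible by $q$. Since $\sum_{q\mid m}\Lambda_D(q)\le\log m$, summing $\log m$ over these values $m$ gives
$$N_L(x)\log X\ge\int_0^x\frac{G(t)}t\,dt+\sum_q\Lambda_D(q)G(x/q).$$
By the hypotheses on $G$, the right side is at least
$$(0.997+b_--b_+)F(x)+\tfrac12\sum_q\Lambda_K(q)G(x/q).$$
Next, Lemma \ref{expl} gives
$$\sum_q\Lambda_K(q)G_2\Big(\frac xq\Big)=x\int_0^x\Phi\Big(\frac xt\Big)dG_2'(t)=x\int_0^x\frac{G_2(t)}{t^2}dt-\gamma_KG_2(x)+x\int_0^xE\Big(\frac xt\Big)dG_2'(t).$$
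For the steps of $G$ we use the second part of that lemma. With $u=\log x$ we obtain
$$\sum_q\Lambda_K(q)G(x/q)\ge x(\mu-\mathcal E)+\big(2(u-2.3)-\max(\gamma_K,0)\big)F(x).$$
As $\log X=u+\frac12\log(D/3)$, (\ref{crit}) now shows that $N_L(x)>F(x)$ for every $L$ of discriminant $-D$. Since $N_L$ is non-decreasing and $F$ is continuous, this contradicts the choice of $x$. \qed

\section{The proof of Theorem \ref{main}}
By Lemma \ref{B3}, (\ref{goal}) holds at $x\ge52$ if $N_L(x)>F(x)$, and at $x\ge1300$ if $N_L(x)\ge F(x)$.

For $D=4$, (\ref{goal}) follows from $B_1\ge B_3$ \cite[Theorem 1]{MR}. For $D=12$ it is clear, since $f=s^2+3t^2$ and $X=2x$. For $D=16,27,28$ there is one class each, with conductor $p=2,3,2$ and $D_0=4,3,7$. The map sending $n$ to $n$ if $p\nmid n$, and to $pn$ otherwise, injects the values for $D_0$ into those for $D$. So $D=16$ and $27$ are settled, and $D=28$ reduces to $D=7$.

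\subsection{The initial range when $\kappa\le0.361$}
Put $P=1/0.361$ for list I, $P=1/0.335$ for list II, and $P=1/\kappa$ if $\kappa\le0.3$. We show that (\ref{goal}) holds for $u=\log x\le3P^2$. For non-arithmetic $L$ the same argument works for all $x$.

By Lemma \ref{small} we may assume $x\ge39$. If (\ref{goal}) fails, then $y\le B_3(x)^2/\xi$ by (\ref{row0}). The numerator in (\ref{sm}) is concave in $y$, so we need only test this value and $y=\sqrt3/2$.

Take $z=2$ and $\kappa=0.361$ in (\ref{sm}). The right side exceeds $B_3(x)-1$ at $x=39,43,48,49$, the jumps of $B_3$ in $[39,52)$. On using $B_3\le F+1$, it also exceeds $F(x)$ for $52\le x\le e^{20}$. For $20\le u\le3P^2$, (\ref{sm}) gives $N_L(x)\ge1.59x/(2.06+u/P)>F(x)$. Here it suffices to test the endpoints, by the concavity of $\sqrt{u-2.3}$.

\subsection{The case $\kappa\le0.361$, $D_0\le4\cdot10^5$}
Put $A=10$ for lists I and II, and $A=1.01P^2$ otherwise. We have $1.44\xi^{1/4}y^{-3/4}\le0.0016\xi+6.6/y$ and $y\le\Delta$, where $\Delta\le11$ for the two lists and $\Delta\le1.38P^2$ otherwise. So (\ref{sm}) gives
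$$N_L(x)\ge M(x):=\frac{1.394(\xi-A)}{S(x)},\qquad S(x)=2+\frac{\log\xi}P\qquad(x\ge39).$$
Let $x_0$ be the largest solution of $M=F$. Then $M\ge F$ on $[e^{3P^2},x_0]$, so (\ref{goal}) holds up to $x_0$.

We apply Proposition \ref{prop} with $n=16$ and $x_k=X_k$. Let $G_2$ be $0$ below 39, $(M-16)_+$ on $[39,x_0]$, and $F-16$ beyond $x_0$. The conditions on the shape of $G$ hold, and differentiation gives $J\le3.5F(x_0)/(x_0u_0)$. If $39\le x'\le x''\le x_0$ and $M\ge F$ on $[x'',x_0]$, then
$$\mu\ge2.853+1.6096P\log\frac{S(x'')}{S(x')}-\frac{16+1.394A/S(x')}{x'}-1.368\sqrt{\log x''-2.3}.$$

For the fields in lists I and II, (\ref{gam}) and (\ref{Z}) give $Z<3$, and then $\mathcal E<0.11$. Take $x'=42$ and $x''=x_0$.
\begin{itemize}
\item For list I we have $u_0=26.15\ldots$, $b<1.2$ and $\mu>1.11$. The right side of (\ref{crit}) is below $1.1$.
\item For list II we have $u_0=32.4\ldots$, $b<2.5$ and $\mu>1.41$. The right side of (\ref{crit}) is below $1.32$.
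\end{itemize}

Now let $P=1/\kappa\ge10/3$. Then $u_0\ge3.8P^2$. Taking $2x'/\sqrt3=4.5P^2$ and $\log x''=3.8P^2$ gives $\mu>0.56P$, the worst case being $P=10/3$. By Lemma \ref{kappa}, $\sqrt{D_0}\le1.905P^2$ and $c\sqrt{D_0}\le2.756P^2$. Hence (\ref{gam}) and (\ref{Z}) give $Z\le2P^2-6$ and
$$b\le\tfrac\pi{12}\sqrt{D_0}+1.86\log c-0.956\le0.5P^2-0.7 .$$
For $c\ge2$ the last step follows from convexity in $\log c$ on $2\le c\le1.6P^2$. Since also $\sqrt\tau\le\min(0.00121P^2,0.4)$, the right side of (\ref{crit}) is at most
$$\frac{0.722}P(0.5P^2+1.6)+\min(0.007P^2,2.3)+\frac{0.333(2P^2-6)}{P^3}+2\tau<0.54P .$$
So Proposition \ref{prop} applies in all cases.

\subsection{The case $D_0>4\cdot10^5$}
Here $P\ge18.2$ and $\Delta\le1.38P^2$. We have no usable information on zeros. Instead we bound $N_L$ below by a lattice sum for which the sum over prime ideals can be evaluated exactly.

Put $\nu=\log\xi$ and $W(\nu)=2U_0(\xi)/(\pi\xi)$. Lemma \ref{sums}a, or row 0 alone if $\xi<y$, gives $|W(\nu)-1|\le\sqrt\Delta\,e^{-\nu/2}$. Let $g(s)=0$ for $s<0$, $g(s)=0.1$ for $0\le s<177$, and $g(s)=0.6/\sqrt s$ for $s\ge177$. Put $\varphi(t)=\frac2\pi\int_{s<\log t}e^s\,dg(s)$. We claim that, for all lattices belonging to $K$ and all $\xi$,
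\begin{equation}\label{eis}
N_L(x)\ge\sum_{\pm v\ne0}\varphi(\xi/|v|^2)=\xi\int W(\nu-s)\,dg(s).
\end{equation}
Note that (\ref{eis}) is invariant under scaling. For $\nu\ge P$ put $\omega=\log\Delta+3\log\nu\le\nu$. Apart from its atom at 0, $dg$ is negative. Discarding $s>\nu-\omega$, we see that
\begin{equation}\label{eisup}
\int W(\nu-s)\,dg(s)\le g(\nu-\omega)+0.2\nu^{-3/2}.
\end{equation}

{\it The range $\nu\le P$.} The right side of (\ref{eis}) is at most $0.064U_0$. If $\xi\le4$, then $U_0\le N_L+12$, and the claim is clear. Otherwise counting by rows gives $U_0\le N_L+3\xi$, so it suffices that $N_L\ge0.21\xi$. This follows from Lemma \ref{small} if $x\le39$, from (\ref{row0}) if $x>39$ and $y\ge\xi/16$, and from (\ref{sm}) in the remaining case.

{\it The range $P\le\nu\le2P^2$.} Use (\ref{row0}) if $y\ge0.011\xi$ and (\ref{sm}) otherwise. This gives $N_L/\xi\ge\min(0.104,\,1.38/(2+\nu/P))$. If $\nu\le11P$, the right side of (\ref{eisup}) is below $0.103$. If $\nu\ge11P$, then $\omega\le\nu/9$, and it is below $0.64/\sqrt\nu$. Both bounds suffice.

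{\it The range $\nu\ge2P^2$.} By induction we may assume (\ref{eis}) at arguments up to $\xi/2$, for all lattices belonging to $K$. For a power $\mathfrak q$ of a prime ideal $\mathfrak p$ put $\Lambda(\mathfrak q)=\log N\mathfrak p$, and let $L_{\mathfrak q}=L\cap\mathfrak q\mathfrak a$, a proper sublattice of $L$. Then
$$\sum_{\mathfrak q:\,v\in L_{\mathfrak q}}\Lambda(\mathfrak q)=\log f(v),\qquad\sum_{N\mathfrak q\mid m}\Lambda(\mathfrak q)\le2\log m .$$
Put $\Theta=\log X=\nu+\log\Delta$. Applying (\ref{eis}) to each $L_{\mathfrak q}$, we get
$$2\Theta N_L(x)\ge\sum_{\pm v\ne0}\varphi(\xi/|v|^2)\log f(v)=\xi\int_{s\le\Theta}T(\Theta-s)\,dg(s),$$
where $T(r)=\frac{2\Delta}\pi e^{-r}\sum_{\pm v,\,f(v)<e^r}\log f(v)$. By partial summation, $|T(r)-(r-1)|\le\Delta(r+2)e^{-r/2}$ for $r\ge0$.

The main term gives $\int_0^\Theta g(s)\,ds-g(\Theta)>1.2\sqrt\Theta+1.71$. We have $\Theta>662$, $\Delta\le0.69\Theta$, and $|g'(s)|\le0.85\Theta^{-3/2}$ for $s\ge\Theta/2$. So the error term gives less than $0.19$. Hence $2\Theta N_L/\xi>1.2\sqrt\Theta+1.5$. On the other hand $\omega+\log\Delta\le5\log\nu$, so $2\Theta$ times the right side of (\ref{eisup}) is below $1.2\sqrt\Theta+0.9$.

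This proves (\ref{eis}). It also shows that $N_L(x)\ge0.6\xi/\sqrt{\nu-\omega}>F(x)$ for $\nu\ge2P^2$. Smaller $\nu$ are covered by Section 7.1.

\subsection{The discriminants of Table 1}
Let $x_k$ be the largest $k$-th value among the reduced forms of discriminant $-D$, divided by $\sqrt{D/3}$. On listing $x_1,\dots,x_{30}$ one finds that $x_{30}<47$ and that $B_3(x_k)<k$ for $k\le30$. This gives (\ref{goal}) for $x\le80$. In Section 8 we check that
\begin{equation}\label{mid}
N_L(x)>F(x)\qquad\text{for }80\le x\le e^{u_0},
\end{equation}
where $u_0$ is as in Table 1.

Apply Proposition \ref{prop} with $n=30$ and $G_2=(F-30)_+$, taken to be 0 below 80. The lists show that $G(t)\le2.4t^{0.8}$ for $t\le81$, which gives the condition on $G(t)t^{-0.8}$. Integration gives $\mu>\Sigma-2.465$ and $J<0.042$. We also have $\delta(t)\le(Z+0.11)t^{-1/2}$ at $t=x_0/x_k$, and $\sum x_k^{-3/4}\le30^{1/4}\Sigma^{3/4}$. So (\ref{crit}) follows from
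$$\Sigma-2.465>\frac{1.368(b+2.3)}{\sqrt{u_0-2.3}}+4.681e^{-u_0/4}\sqrt{Z+0.11}\;\Sigma^{3/4}+0.043\max(Z,1).$$
This holds for every row of Table 1. By Lemma \ref{kappa}, all lattices have now been dealt with. \qed

\section{Computations used in the proof}
In Table 1 the entries for $\Sigma$ are lower bounds, and those for $b$, $Z$, $\kappa$ and $z(D)$ are upper bounds. The closest case is $D=15$. There the numbers $x_k\sqrt5$ are
\begin{center}
2, 4, 6, 9, 12, 17, 18, 20, 24, 27, 31, 34, 38, 45, 47,\\
49, 51, 54, 60, 62, 68, 72, 76, 80, 83, 92, 93, 95, 98, 102.
\end{center}

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{|r|rrrrr||r|rrrrr|}\hline
\multicolumn{6}{|c||}{$u_0=12$}&\multicolumn{6}{c|}{$u_0=14$}\\ \hline
$D$&$\Sigma$&$b$&$Z$&$\kappa$&$z(D)$&$D$&$\Sigma$&$b$&$Z$&$\kappa$&$z(D)$\\ \hline
7&4.45&$-0.53$&0.31&&&19&6.1&$-0.12$&1.10&0.436&1.72\\
8&5.49&$-0.53$&0.37&&&23&5.1&0.10&0.62&0.400&1.67\\
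11&5.20&$-0.27$&0.56&&&24&5.1&$-0.38$&0.85&0.409&1.70\\
15&3.79&$-0.53$&0.51&&&44&5.4&0.42&0.56&0.369&1.66\\
20&4.52&$-0.38$&0.69&&&48&5.1&0.45&0.16&0.434&1.78\\
32&4.58&0.51&0.37&&&51&4.9&0.14&1.63&0.397&1.70\\
35&4.34&$-0.13$&1.16&&&55&4.4&0.19&1.23&0.413&1.76\\
36&5.02&0.24&0.21&0.445&1.84&60&5.3&0.68&0.51&0.431&1.78\\
39&4.61&0.06&0.88&0.447&1.78&64&4.5&0.87&0.21&0.417&1.82\\
63&4.44&0.57&0.31&0.441&1.88&75&5.0&0.67&0.16&0.405&1.80\\
&&&&&&80&5.0&0.66&0.69&0.373&1.69\\
&&&&&&84&4.4&$-0.01$&1.63&0.382&1.70\\
&&&&&&96&4.4&0.66&0.85&0.409&1.77\\
&&&&&&99&4.6&1.26&0.56&0.369&1.77\\ \hline
\end{tabular}
\caption{The remaining discriminants}
\end{table}

For the rows in which $z(D)$ is given, (\ref{mid}) follows from (\ref{sm}). Indeed $y\le5$, so the numerator is at least $\xi-1.82-1.605\xi^{1/4}$. The denominator is at most $1.88+0.442\log\xi$ if $u_0=12$, and at most $1.82+0.436\log\xi$ if $u_0=14$. The resulting bound exceeds $F(x)$ throughout the range. It comes closest near $x=1560$ and at $x=e^{u_0}$.

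For the other seven rows we sieve up to $\sqrt X$, as in the half-dimensional sieve \cite{Iw}. Choose a prime ideal $\mathfrak p$ above each split prime $p$, and let $p_1\in\{2,3\}$ be the least split prime. Consider the vectors with $f(v)<X$ that lie in no $\mathfrak pL$ with $p\le\sqrt X$. A value below $X$ has at most one prime factor above $\sqrt X$, and the only units are $\pm1$. So each value is taken by at most two pairs $\pm v$ of these vectors.

The set $L\setminus\mathfrak p_1L$ consists of $p_1-1$ cosets, and each of them meets $\mathfrak pL$ in a coset of $\mathfrak p\mathfrak p_1L$. All these lattices have discriminant $-D$, so that $0.94\le y\le3$ after scaling. For such $y$ the error in Lemma \ref{sums}a is at most $2.3\sqrt\xi+4.4$. Therefore
\begin{equation}\label{sieve}
N_L(x)\ge\frac{p_1-1}4\Big\{\frac{\pi\xi}{p_1}\Big(1-\sum\frac1p\Big)-2.3\sqrt{\frac\xi{p_1}}\Big(1+\sum\frac1{\sqrt p}\Big)-4.4\Big(1+\sum1\Big)\Big\},
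\end{equation}
where the sums run over the split primes with $p_1<p\le\sqrt X$.

Let $x'<x''$ be consecutive division points in Table 2, the last one being $e^{12}$. One checks that the right side of (\ref{sieve}) at $x'$, with the sums extended as for $x''$, exceeds $F(x')$. Since $F(x)/x$ decreases, (\ref{mid}) holds on $[x',x'']$.

Below the first division point we count directly. An entry $(X,n)$ in Table 2 means that each form of discriminant $-D$ takes at least $n$ positive values not exceeding $X$. The first entry of each row corresponds to an $x<80$. Each $n$ exceeds the value of $F$ at the $x$ of the next entry or, for the last entry, at the first division point. This completes the verification of (\ref{mid}).

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{|r|l|l|}\hline
$D$&$(X,n)$&division points\\ \hline
7&(122,47), (200,72), (320,109), (500,162)&500, 850, 1800, 4000, 10000, 30000\\
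15&(178,48), (300,75), (490,118), (800,177)&550, 950, 1650, 3000, 8000, 22000, 60000\\ \hline
8&(130,60), (280,116)&\\
11&(150,54), (290,90), (400,120)&for all five:\\
20&(205,58), (430,105), (500,120)&350, 600, 1300, 2500, 6000, 25000\\
32&(260,58), (540,110), (600,120)&\\
35&(273,55), (500,95), (700,125)&\\ \hline
\end{tabular}
\caption{Counts and division points for the sieve}
\end{table}

\begin{thebibliography}{99}
\bibitem{BG} V. Blomer and A. Granville, Estimates for representation numbers of quadratic forms, {\it Duke Math. J.} {\bf 135} (2006), 261--302.
\bibitem{Cox} D.A. Cox, {\it Primes of the form $x^2+ny^2$}, Wiley, New York, 1989.
\bibitem{Fo} L.R. Ford, Fractions, {\it Amer. Math. Monthly} {\bf 45} (1938), 586--601.
\bibitem{Ha} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, {\it Invent. Math.} {\bf 50} (1979), 279--293.
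\bibitem{Ih} Y. Ihara, On the Euler--Kronecker constants of global fields and primes with small norms, {\it Progr. Math.} {\bf 253} (2006), 407--451.
\bibitem{Iw} H. Iwaniec, The half dimensional sieve, {\it Acta Arith.} {\bf 29} (1976), 69--95.
\bibitem{Ku} S. K\"uhnlein, Partial solution of a conjecture of Schmutz, {\it Arch. Math. (Basel)} {\bf 67} (1996), 164--172.
\bibitem{LLS} Y. Lamzouri, X. Li and K. Soundararajan, Conditional bounds for the least quadratic non-residue and related problems, {\it Math. Comp.} {\bf 84} (2015), 2391--2412.
\bibitem{Le} T. Leinster, The magnitude of metric spaces, {\it Doc. Math.} {\bf 18} (2013), 857--905.
\bibitem{MO} P. Moree and R. Osburn, Two-dimensional lattices with few distances, {\it Enseign. Math.} {\bf 52} (2006), 361--380.
\bibitem{MR} P. Moree and H.J.J. te Riele, The hexagonal versus the square lattice, {\it Math. Comp.} {\bf 73} (2004), 451--473. Numbering as in arXiv:math/0204332.
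\bibitem{Pl} D.J. Platt, Numerical computations concerning the GRH, {\it Math. Comp.} {\bf 85} (2016), 3009--3027.
\bibitem{PT} D. Platt and T. Trudgian, The Riemann hypothesis is true up to $3\cdot10^{12}$, {\it Bull. Lond. Math. Soc.} {\bf 53} (2021), 792--797.
\bibitem{SS} P. Schmutz Schaller, Geometry of Riemann surfaces based on closed geodesics, {\it Bull. Amer. Math. Soc. (N.S.)} {\bf 35} (1998), 193--214.
\bibitem{Si} C.L. Siegel, {\it Lectures on advanced analytic number theory}, Tata Institute, Bombay, 1961.
\bibitem{Wi} T. Willging, On a conjecture of Schmutz, {\it Arch. Math. (Basel)} {\bf 91} (2008), 323--329.
\end{thebibliography}
\end{document}
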